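# Rank equals genus for Heegaard splittings of large distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** There is a universal constant $C$ such that, if a closed orientable 3-manifold has a genus $g$ Heegaard splitting of Hempel distance at least $Cg^2$, then its fundamental group has rank $g$ and exactly two Nielsen classes of generating $g$-tuples. The proof rests on a quantitative form of Lecuire's injectivity theorem for doubly incompressible laminations. It does not use geometrization.

## 1. Introduction

Let $M=V\cup_SW$ be a Heegaard splitting of genus $g\ge2$ of a closed orientable 3-manifold. Its Hempel distance $\operatorname{dist}(S)$ is the distance in the curve graph of $S$ between the meridians of $V$ and those of $W$ [He].

The rank of $\pi_1M$ is at most the Heegaard genus of $M$, and Waldhausen asked whether the two are equal. They need not be [BZ], even for hyperbolic $M$ [Li]. Scharlemann and Tomova [ST] proved that $S$ has minimal genus if $\operatorname{dist}(S)>2g$. We settle the algebraic counterpart: *does large distance alone force $\pi_1M$ to have rank $g$?*

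The best previous results I know of are these.

- Namazi and Souto [NS] proved that the rank is $g$ when the gluing map is a sufficiently high power of a fixed generic pseudo-Anosov map. The power depends on the map. For Nielsen classes in these examples, see also [So].
- Biringer and Souto [BS1] proved the analogue for mapping tori, asked for in [So, Problem 6]: large translation distance forces rank $2g+1$.
- Biringer and Souto [BS2] bounded the genus in terms of the rank and the injectivity radius. Zevenbergen [Ze] proved that rank equals genus for all but finitely many closed arithmetic hyperbolic 3-manifolds of each rank.
- Hamenstädt and Jäckel [HJ] constructed the hyperbolic metric, with a lower volume bound, when the distance exceeds a non-effective constant depending on $g$.

**Theorem.** *There is a constant $C$, independent of $M$ and $g$, with the following properties.*

1. *If $1\le k<g$ and $\operatorname{dist}(S)\ge Ck^2$, then $\pi_1M$ cannot be generated by $k$ elements.*
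2. *If $\operatorname{dist}(S)\ge Cg^2$, then $\pi_1M$ has rank $g$. It has exactly two Nielsen classes of generating $g$-tuples: the images of the bases of $\pi_1V$, and the images of the bases of $\pi_1W$.*

There is no hypothesis on the injectivity radius, on subsurface projections, or on the form of the gluing map. In particular, if $M$ has rank $k\geq1$ smaller than its Heegaard genus, then all its Heegaard splittings have distance less than $Ck^2$. I do not know whether the quadratic bound is optimal.

**Method.** Lecuire [Le], building on Thurston and Otal, showed that a lamination meeting all essential discs and annuli behaves as if the boundary were incompressible. The condition on discs excludes homoclinic leaves. The condition on annuli excludes biasymptotic leaves and gives an injectivity theorem. Lemma 2.1 and Proposition 4.3 are finite-scale versions of these two statements. They yield a uniformly hyperbolic graph on which $\pi_1M$ acts, and whose quotient has diameter at least proportional to $\operatorname{dist}(S)$. We then use minimal carrier graphs, as in [Wh, KW, So].

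**Conventions.** The letter $C$ and the word "bounded" refer to universal constants, and $a\gtrsim b$ means $a\ge b-C$. We assume throughout that $\operatorname{dist}(S)$ exceeds a sufficiently large universal constant. Put $F=\pi_1V$, $F'=\pi_1W$ and $G=\pi_1M$.

## 2. A flat surface and its scales

Choose systems $\mathbf a,\mathbf b$ of $g$ curves each, bounding discs that cut $V$ and $W$ into balls, with $N=i(\mathbf a,\mathbf b)$ minimal. They fill $S$. The dual cell structure has $N$ squares. Make these unit squares, with $\mathbf a$ horizontal and $\mathbf b$ vertical.

This metric is locally CAT(0). By Gauss–Bonnet it has fewer than $4g$ singular points, with fewer than $12g$ vertical and $12g$ horizontal directions issuing from them in total.

Write $x(p)$ and $y(p)$ for the horizontal and vertical lengths of a path $p$. We use the following standard facts.

- Geodesics minimize both $x$ and $y$ in their homotopy class rel endpoints. If the endpoints are vertices, some edge path also realizes both minima.
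- In a free homotopy class $c$, the minima are $i(c,\mathbf b)$ and $i(c,\mathbf a)$, and one edge loop realizes both.

A *horizontal* or *vertical segment* will always avoid singular points. A simple closed curve consisting of a horizontal and a vertical segment, one of which may be a point, is essential, by uniqueness of geodesics in the universal cover.

Let $\Pi$ be the planar surface obtained by cutting $S$ along $\mathbf a$. The horizontal edges form a spine $\Theta$ of $\Pi$. Let $S_V$ be the boundary of the universal cover of $V$. Collapsing horizontal leaves gives an $F$-equivariant map $\rho:S_V\to T$ to the Cayley tree of $F$, and $y(p)$ is the length of $\rho\circ p$.

Let $\mu$ be the least value of $i(c,\mathbf b)$ over essential simple closed curves $c$ disjoint from $\mathbf a$. Such curves are meridians of $V$. Define $\nu$ by exchanging $\mathbf a$ and $\mathbf b$. Then $\mu,\nu\le N$. A *wave* is an essential embedded arc in $\Pi$ with both ends on one boundary circle.

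**Lemma 2.1.**

(a) *Every wave has $x\ge\mu/2$.*

(b) *If $p$ is a geodesic in $S_V$ with $x(p)<\mu/2$, then $\rho\circ p$ does not backtrack.*

(c) *A loop in $S_V$ with $x<\mu/2$ is null-homotopic.*

*Proof.* (a) The ends of a wave $\omega$ cut a copy of a curve $a\subset\mathbf a$ into arcs $\alpha,\beta$. One of $\omega\cup\alpha$ and $\omega\cup\beta$, say the first, separates the two copies of $a$ after being pushed into the interior of $\Pi$. It can replace $a$ in the system, so minimality of $N$ gives $x(\omega)\ge x(\beta)$. Hence $\mu\le x(\omega\cup\beta)\le2x(\omega)$.

(b) At a backtrack, $p$ leaves an open horizontal cylinder, follows a possibly constant path $\sigma$ over $\Theta$, and re-enters the same side of that cylinder. The projection of $\sigma$ is embedded, since embedded loops in $\Theta$ have length at least $\mu$. Extend it vertically at both ends to $\mathbf a$. The resulting arc is essential because $p$ minimizes $y$. It is a wave contradicting (a).

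(c) By (b), the geodesic representative rel basepoint is horizontal. If it were nonconstant, its projection would contain an embedded horizontal loop, of length at least $\mu$. ∎

Put $K=1000g$. An essential simple closed curve $c$ is *$h$-short* if
$$i(c,\mathbf a)\le Kh,\qquad i(c,\mathbf b)\le KN/h .$$
Following short curves as $h$ varies is an idea from [MM, Bo].

**Lemma 2.2.** *There are $n\ge\operatorname{dist}(S)/C$ and numbers $h_1,\dots,h_n$ such that, with $w_i=N/h_i$:*

- **(S1)** *$h_{i+1}\ge Kh_i$, $Kw_1<\mu$ and $Kh_n<\nu$. In particular $h_1,w_n>K$.*
- **(S2)** *If $i\ne j$, an $h_i$-short curve and an $h_j$-short curve have distance at least $7$.*
- **(S3)** *A loop in $S$ with $y\le Kh_i$ and $x\le Kw_{i+1}$ is null-homotopic.*
- **(S4)** *A properly embedded annulus or Möbius band in $V$ or $W$ with an $h_i$-short boundary component is a boundary-parallel annulus.*

*Proof.* Short curves exist for every integer $h\ge1$. If $h\ge\nu$, use the curve defining $\nu$. Otherwise, a subarc of $\mathbf b$ of length $h$ cuts $\mathbf a$ into at least $h$ arcs. One has length at most $N/h$ and closes up to an $h$-short curve.

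Suppose $c$ is $h$-short and $c'$ is $h$-short or $Kh$-short. Realize each in minimal position with $\mathbf a$ and $\mathbf b$. Their union meets $\mathbf a$ in $y\le2K^2h$ points and $\mathbf b$ in $x\le2KN/h$ points. If no component of $\mathbf a$ misses $c\cup c'$, then some arc $J$ of $\mathbf a\setminus(c\cup c')$ contains at least $N/y$ points of $\mathbf b$. One of the arcs of $\mathbf b\setminus J$ meets $c\cup c'$ at most $xy/N$ times, and we close it up along $J$. In either case, some essential curve meets $c\cup c'$ at most $4K^3$ times.

Aougab [Ao] proved that, for all sufficiently large $g$, curves at distance $d\geq3$ intersect more than $(3g-4)^{(d-2)/2}$ times. For the remaining genera we use $d\le2\log_2i+2$ [He]. So $c$ and $c'$ are within a universal distance $\kappa\ge2$.

Choose $K^j$-short curves $c_j$, with $c_0\subset\mathbf a$ and with $c_j$ a meridian of $W$ for large $j$. Let $f(j)$ be the distance from $c_j$ to the meridians of $V$. Put $n=\lfloor\operatorname{dist}(S)/(10\kappa)\rfloor-1$, and let $h_i=K^j$ for the least $j$ with $f(j)\ge10\kappa i$.

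The distance from any $h_i$-short curve to the meridians of $V$ is within $2\kappa$ of $10\kappa i$. This gives (S2), and shows that these curves have distance at least $2$ from all meridians of $V$ and $W$. In particular, the curves defining $\mu$ and $\nu$ are not $h_i$-short, which gives (S1). An essential loop as in (S3) is homotopic to an edge loop containing a simple curve that is both $h_i$-short and $h_{i+1}$-short, contrary to (S2).

An annulus as in (S4) is incompressible, hence boundary-compressible. Unless it is boundary-parallel, boundary compression produces a meridian disjoint from it, which is impossible. For a Möbius band, apply this to the frontier of a regular neighbourhood: the handlebody would be a solid torus. ∎

Property (S4) is the form of double incompressibility that we need. Properties (S1)–(S4) are symmetric under
$$V\leftrightarrow W,\qquad x\leftrightarrow y,\qquad h_i\leftrightarrow w_{n+1-i}.$$
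So every later statement about $V$ has a counterpart for $W$. Note also that horizontal segments shorter than $\mu$, and vertical segments shorter than $\nu$, are embedded in $S$.

## 3. Recurrence

A *return curve* of a horizontal segment $J$ consists of a vertical segment meeting $J$ exactly in its endpoints, closed up along $J$.

**Lemma 3.1.** *Let $J\subset S$ be a horizontal segment of length $w_i$, where $i<n$.*

(a) *Every return curve of $J$ is within distance $2$ of an $h_i$-short curve.*

(b) *$J$ meets every simple closed curve $c$ made of a vertical segment of length at most $h_{i+1}$ and a horizontal segment of length at most $10w_{i+1}$.*

(c) *$J$ meets every vertical segment $p$ of length $h_{i+1}$.*

*Proof.* The segment $J$ cuts $\mathbf b$ into at least $w_i-1$ arcs, of total length at most $N$. At least $w_i/3$ of them have length at most $2h_i$, and these give $h_i$-short return curves. Collapsing $J$ shows that any two return curves have intersection number at most one. This proves (a).

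If $c$ misses $J$, every arc of $\mathbf b\setminus J$ that meets $c$ meets its horizontal side. There are at most $10w_{i+1}+1<w_i/3$ such arcs. So an $h_i$-short curve misses the $h_{i+1}$-short curve $c$, contrary to (S2). This proves (b).

For (c), some arc $\alpha$ of $\mathbf a\setminus p$ has length at most $2w_{i+1}$. Close it up along $p$ and apply (b). If $J$ missed $p$, it would meet $\alpha$ and hence lie in $\alpha$, which is too short. ∎

A *track* is the image in $T$ of a vertical segment of $S_V$. By Lemma 2.1, it is a geodesic of the same length.

**Lemma 3.2.** *For $1\le i\le n-3$ there is a track $\omega_i$ of length $2h_i$ such that every track $\Omega$ of length at least $4h_{i+3}$ has the following properties.*

(a) *If $\mathcal R=\{\theta\in F:\theta\omega_i\subset\Omega\}$, then $\mathcal R^{-1}\mathcal R$ generates $F$.*

(b) *$\Omega$ does not lie on the axis of an element of translation length at most $h_i/2$.*

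*Proof.* At most $12g(h_i+1)$ points of $\mathbf a$ are within vertical distance $h_i$ of a singular point. So some segment $J\subset\mathbf a$ of length $w_{i+1}<w_i/(25g)$ avoids them. Lift it to $\tilde J\subset S_V$. All vertical segments of length $2h_i$ centred on $\tilde J$ have the same track, which we call $\omega_i$.

Take a vertical segment with track $\Omega$, and let $p\subset S$ be the projection of its middle part of length $3h_{i+3}$. Choose $J'\subset J$ of length $w_{i+2}$. By Lemma 3.1(c), the connected graph $p\cup J$ contains return curves of both $J$ and $J'$. By Lemma 3.1(a) and (S2), they have distance at least $3$. Hence $p\cup J$ fills $S$ and carries $\pi_1S$.

Let $\theta_1\tilde J,\theta_2\tilde J,\dots$ be the successive translates of $\tilde J$ met by this middle part. Each $\theta_s$ lies in $\mathcal R$, and we have just shown that the elements $\theta_s^{-1}\theta_{s+1}$ generate $F$. This proves (a).

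Suppose $\Omega$ lies on an axis $\Lambda$ as in (b). The axes $\theta^{-1}\Lambda$, for $\theta\in\mathcal R$, all contain $\omega_i$. In a free action on a tree, two axes coincide if their overlap exceeds the sum of the translation lengths. So these axes are one line, which $F$ preserves by (a). This is impossible. ∎

The next lemma plays the role of the Thurston–Canary covering theorem. An *arc* in a graph is an edge path without repeated edges whose interior vertices have valence two.

**Lemma 3.3.** *Let $H<F$ have infinite index. Let $\Gamma\subset H\backslash T$ be a subgraph that is a union of at most $m$ of its arcs, each of length at most $h_i/2$. If $j=i+8m+8\le n$, then no track of length $h_j$ projects into $\Gamma$.*

*Proof.* Let $E_l$ be the set of cosets $H\gamma$ such that $\gamma\omega_l$ projects into $\Gamma$. We first show that $|E_{i+4}|\le2m$.

Let $u=u_1u_2\cdots$ be the word spelled by the full edges of $\omega_{i+4}$. Its least period exceeds $h_i/2$, by Lemma 3.2(b). The critical factorization theorem [Lo, Ch. 8] gives a position $1\le t<|u|$ with this property: if $q\geq1$ and $u_s=u_{s+q}$ for all $t-q<s\le t$ for which both letters exist, then $q$ is at least the least period of $u$.

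Each element of $E_{i+4}$ gives a path in $\Gamma$ spelling $u$, and is determined by the oriented edge spelling $u_{t+1}$. Suppose two of these edges lay in one arc with the same direction, $q$ edges apart. Reading the part of the arc between them along both paths would give the equalities above with $q\le h_i/2$. Hence $|E_{i+4}|\le2m$.

Now let $\mathcal R=\{\theta:\theta\omega_l\subset\omega_{l+4}\}$. Then $E_{l+4}\theta\subset E_l$ for all $\theta\in\mathcal R$. If $0<|E_{l+4}|=|E_l|<\infty$, then $E_l$ is invariant under $\mathcal R^{-1}\mathcal R$, hence under $F$, and $H$ has finite index. So the cardinalities strictly decrease until they vanish, and $E_{j-4}=\emptyset$. But every track of length $h_j$ contains a translate of $\omega_{j-4}$. ∎

## 4. Uniform injectivity

For points or subsets $P,Q$ of $S_V$, let $x(P,Q)$ be the infimum of $x$ over paths joining them. Between vertices it is attained, both by an edge path and by a geodesic.

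**Lemma 4.1.** *Let $2\le i\le n-4$. If two vertical segments $p,q\subset S_V$ have the same track, of length $h_{i+4}$, then $x(p,q)\le w_{i-1}$.*

*Proof.* Suppose not. After small horizontal translations, $p$ and $q$ project to disjoint embedded arcs in $S$. Let $e_1,\dots,e_L$ be the successive edges of $T$ whose midpoints lie in the track. Over the midpoint of $e_s$ is a lift of a circle of $\mathbf a$, containing points $p_s\in p$ and $q_s\in q$. Call the projection of $\{p_s,q_s\}$ to $\mathbf a$ the *$s$-th pair*.

*Step 1: the first $\lfloor h_i/2\rfloor$ pairs are pairwise unlinked.* Suppose that pairs $s<s'$ among them are linked on a circle. Then some $\gamma\in F$ sends $e_{s'}$ to $e_s$, and $\{\gamma p,\gamma q\}$ links $\{p,q\}$ over $e_s$.

Consider an adjacent copy of $\Pi$ that both pairs of paths cross completely. The arcs of $p$ and $q$ cut it into two parts, and the arcs of $\gamma p$ and $\gamma q$ lie in different parts. They exit through a common circle, which must therefore be the exit circle of $p$ and $q$. On that circle the pairs are linked again. Thus the two edge sequences agree, in both directions, until one of them ends.

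If $\gamma$ reverses the direction of the track, it preserves the interval from $e_s$ to $e_{s'}$ and so fixes a point, which is impossible. Otherwise $e_1\cdots e_L$ lies on the axis of $\gamma$, whose translation length is $s'-s\le h_i/2$. This contradicts Lemma 3.2(b).

*Step 2: an embedded annulus.* Join these pairs by disjoint chords in the discs bounded by $\mathbf a$. Two consecutive chords and the arcs of $p,q$ between them form a simple closed curve on the boundary of the ball obtained by cutting $V$ along the discs. These curves are disjoint, so they bound disjoint discs in the ball. Together these discs form an embedded band in $V$ between the projections of $p$ and $q$.

The chords cut the meridian discs into regions, with a dual forest. A region adjacent to just one chord contains an arc of $\mathbf a$ longer than $w_{i-1}$, so there are fewer than $h_{i-1}$ such regions. A forest has no more branch vertices than leaves. Hence at least $\lfloor h_i/2\rfloor-2h_{i-1}\ge h_i/3$ regions are quadrilaterals bounded by two chords. One of them meets $\mathbf a$ in total length at most $3w_i$. Let $s<s'$ index its chords.

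This quadrilateral and the part of the band from chord $s$ to chord $s'$ form a properly embedded annulus or Möbius band $\mathcal A\subset V$. Its boundary curves are essential: in the first case each consists of a vertical and a horizontal segment, and in the second case $V$ would otherwise contain a projective plane. They are $h_i$-short. By (S4), $\mathcal A$ is parallel to an annulus $\mathcal A_0\subset S$.

*Step 3: the annulus is narrow.* Let $p',q'$ be the parts of $p,q$ from index $s$ to index $s'$. Their track is $[z,\gamma z]$, where $z$ is the midpoint of $e_s$ and now $\gamma e_s=e_{s'}$. The annulus $\mathcal A_0$ lifts to a strip in $S_V$. Its boundary consists of the $\langle\gamma\rangle$-translates of $p'$ and $q'$, together with horizontal arcs over $\langle\gamma\rangle z$.

The interval $[z,\gamma z]$ meets the axis of $\gamma$ in a fundamental domain. A generic point of this domain lies in no other $\langle\gamma\rangle$-translate of the interval. The horizontal circle over that point therefore crosses the boundary of the strip exactly twice, once in $p'$ and once in $q'$. So an arc of it joins $p$ to $q$ inside the strip. This arc is longer than $w_{i-1}$, and the projection of its interior misses $\partial\mathcal A_0$. This contradicts Lemma 3.1(b). ∎

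**Lemma 4.2.** *Let $1\le i<n$, and let $p$ be a geodesic in $S_V$ with $x(p)\le w_{i+1}$ and $y(p)\ge h_{i+1}$. Then some vertical segment of length $h_i$ starts on $p$ and has its track in $\rho(p)$.*

*Proof.* In a subpath with $y=10gh_i$, choose $5g$ subpaths with $y=h_i$ and disjoint images in $T$. For each, try to develop a Euclidean right triangle with that subpath as hypotenuse and a vertical side starting at its initial point, by drawing horizontal segments from the subpath. If no singular point is met, the vertical side is the required segment.

Otherwise each subpath is joined horizontally to a singular point, by a path of length at most $w_{i+1}$. These $5g$ singular points have distinct images in $T$, but two have the same image in $S$. The path between them along $p$ projects to an essential loop with $x\le3w_{i+1}$ and $y\le10gh_i$, contrary to (S3). ∎

**Proposition 4.3.** *Let $9\le k\le n$, and let $P,Q,P',Q'$ be vertices of $S_V$ with $x(P,Q),x(P',Q')\le w_k$. If $[\rho P,\rho Q]\cap[\rho P',\rho Q']$ has length at least $h_k$, then $x(P,P')\le w_{k-8}$.*

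*Proof.* Join the two pairs by geodesics $p,p'$ with $x\le w_k$. Their images in $T$ do not backtrack. Lemma 4.2 gives a vertical segment of length $h_{k-1}$ starting on $p$, with track in the overlap. Applied to the part of $p'$ over this track, it gives a vertical segment of length $h_{k-2}$ starting on $p'$. Lemma 4.1 now yields $x(P,P')\le w_{k-7}+2w_k\le w_{k-8}$. ∎

## 5. A hyperbolic graph for the handlebody

Extend the scales by $h_0=w_{n+1}=1$ and $w_0=h_{n+1}=\infty$. Define a graph $\mathcal B$ with vertices $(P,k)$, where $P$ is a vertex of $S$ and $0\le k\le n+1$. We call $k$ the *level*. Join $(P,k)$ to $(P,k+1)$. For each edge path in $S$ from $P$ to $Q$ with $x\le w_k$ and $y\le h_k$, add an edge from $(P,k)$ to $(Q,k)$. This is a discrete analogue of the Cannon–Thurston singular Sol metric.

The natural map $\mathcal B\to S$ is surjective on $\pi_1$. Let $X$ and $Y$ be the covers of $\mathcal B$ with deck groups $F$ and $G$. A vertex of $X$ is a pair $A=(P,k)$ with $P$ a vertex of $S_V$. We write $|A|=k$ and $\rho A=\rho P$.

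By Lemma 2.1(b), and connectedness of $\Theta$ when $k=0$, the vertices $(P,k)$ and $(Q,k)$ are equal or adjacent exactly when
$$x(P,Q)\le w_k\quad\text{and}\quad d_T(\rho P,\rho Q)\le h_k. \tag{1}$$

For an interval $I\subset T$, let $\operatorname{lev}(I)$ be the largest $k$ for which there are vertices $R,R'$ over $I$ with $x(R,R')\le w_k$ and $d_T(\rho R,\rho R')\ge h_k$, or $0$ if there is none. A track between vertices of $T$ is the image of a vertical edge path, obtained by pushing horizontally. With Lemma 4.2, this gives, for $k\ge1$,
$$\begin{aligned}&I\text{ contains a track of length }h_k+2\ \Rightarrow\ \operatorname{lev}(I)\ge k,\\&\operatorname{lev}(I)\ge k+1\ \Rightarrow\ I\text{ contains a track of length }h_k.\end{aligned}\tag{2}$$

**Proposition 5.1.** *The graph $X$ is hyperbolic with a universal constant. The highest level on a geodesic from $A$ to $B$ differs by a bounded amount from $\max\{|A|,|B|,\operatorname{lev}[\rho A,\rho B]\}$.*

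*Proof.* We use the criterion of Masur–Schleimer and Bowditch [Bo, Proposition 3.1]. Suppose each pair of vertices $A,B$ of a graph lies in a connected subgraph $\eta(A,B)$ such that:

- $\eta(A,B)$ has bounded diameter when $d(A,B)\le1$;
- $\eta(A,B)$ lies in a bounded neighbourhood of $\eta(A,Z)\cup\eta(Z,B)$ for every $Z$.

Then the graph is hyperbolic, and geodesics are Hausdorff close to these subgraphs, with constants depending only on the two bounds.

*Definitions.* For vertices $U=(R,k)$ and $U'=(R',k')$, let $U\wedge U'$ be the largest $l\le\min(k,k')$ with $x(R,R')\le w_l$. Then
$$U\wedge U''\ge\min(U\wedge U',U'\wedge U'')-1.\tag{3}$$
If $\rho U=\rho U'$, let $[U,U']$ be the path that descends from $U$ to level $U\wedge U'$, crosses by at most one edge, and ascends to $U'$. We call its descending and ascending parts its *legs*. By (1) and (3), triangles of such paths are $2$-slim.

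Say that $(R,k)$ *sees* $A=(P,i)$ if either

(i) some vertex $R'$ over $[\rho R,\rho P]$ has $x(R,R')\le w_k$ and $d_T(\rho R,\rho R')\ge h_k$; or

(ii) $k\le i$ and $x(R,P)\le w_k$.

This always holds for $k=0$, and it persists when $k$ is lowered. For each vertex $t\in T$, choose a vertex $A_t$ of maximal level over $t$ that sees $A$, taking $A_{\rho A}=A$. We claim that
$$U\text{ lies over }t\text{ and sees }A\ \Rightarrow\ U\wedge A_t\ge|U|-8.\tag{4}$$
Lower $A_t$ to level $|U|$. If both vertices satisfy (ii), use the triangle inequality. If one satisfies (i), then both do, and Proposition 4.3 applies. This proves (4).

*Comparing fibres.* Let $t'\in[t,\rho A]$ be a vertex, and let $\lambda$ be least with $d_T(t,t')\le h_\lambda$. Then:

- **(P1)** If $|A_t|>\lambda$, then $A_t\wedge A_{t'}\gtrsim|A_t|$.
- **(P2)** If $U$ lies over $t$, then $U\wedge A_t\gtrsim U\wedge A_{t'}$.
- **(P3)** If also $t'\in[t,\rho B]$, then $A_t\wedge B_t\gtrsim\min(|A_t|,\lambda)$.

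For (P1), put $k=|A_t|$. An edge path witnessing (i) or (ii) passes through a vertex $R_1$ over $t'$. Since $h_k-h_\lambda\ge h_{k-1}$, the vertex $(R_1,k-1)$ sees $A$. For (P2), if $U=(R,i)$ and $k=U\wedge A_{t'}\geq1$, concatenating paths shows that $(R,k-1)$ sees $A$. For (P3), when $k<\lambda$ a witnessing path can be truncated over $t'$, so a level $k$ vertex over $t$ sees $A$ exactly when it sees $B$. In each case (4) finishes the argument.

Now set
$$\eta(A,B)=\bigcup_{t\in[\rho A,\rho B]}[A_t,B_t].$$
Its highest level is $\max\{|A|,|B|,\operatorname{lev}[\rho A,\rho B]\}$. We verify the criterion for a bounded neighbourhood of this set.

*Connectedness.* Let $t,t'$ be adjacent in $[\rho A,\rho B]$, with $t'$ nearer $\rho A$. Put $l=A_t\wedge B_t$ and $l'=A_{t'}\wedge B_{t'}$. Here $\lambda=0$, so (P1) gives $A_t\wedge A_{t'}\gtrsim l$. By (P2) for $B$ and (3), $l'\gtrsim A_{t'}\wedge B_t\gtrsim l$. By symmetry $l\gtrsim l'$. So by (1), the bottoms of $[A_t,B_t]$ and $[A_{t'},B_{t'}]$ are a bounded distance apart.

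*Adjacent endpoints.* The case $A=(P,i)$, $B=(P,i+1)$ is clear. Suppose $A,B$ are equal or adjacent at level $i$. Over each $t\in[\rho A,\rho B]$, the corresponding edge path supplies a vertex $(R,i)$ that sees both and is within distance one of $A$. No higher vertex over $t$ sees either. By (4), $\eta(A,B)$ is bounded.

*Slim triangles.* Let $t'$ be the point of $[\rho B,\rho Z]$ nearest to a vertex $t$. We claim that $[B_t,Z_t]$ either is bounded or lies in a bounded neighbourhood of $[B_{t'},Z_{t'}]$.

Put $l=B_t\wedge Z_t$ and $l'=B_{t'}\wedge Z_{t'}$, and suppose that $|B_t|-l$ exceeds a large universal constant. By (P3), $l\gtrsim\lambda$. So (P1) applies and gives $m:=B_t\wedge B_{t'}\gtrsim|B_t|$. By (P2) and (3),
$$l\gtrsim B_t\wedge Z_{t'}\gtrsim\min(m,l'),$$
and therefore $l\gtrsim l'$. The interval of levels $[\max(\lambda,l'),m]$ is thus nonempty, and contains $[l,|B_t|]$ up to bounded error. At each of its levels, (1) shows that the vertex below $B_t$ is within distance one of the vertex below $B_{t'}$, which lies on $[B_{t'},Z_{t'}]$.

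So the leg below $B_t$, if long, is close to $[B_{t'},Z_{t'}]$. The same holds for the other leg, and the claim follows.

Finally let $t\in[\rho A,\rho B]$. By symmetry we may assume $t\in[\rho A,\rho Z]$. The path $[A_t,B_t]$ is close to $[A_t,Z_t]\cup[Z_t,B_t]$. The first of these lies in $\eta(A,Z)$. By the claim, the second is close either to $Z_t\in\eta(A,Z)$ or to $\eta(Z,B)$. ∎

## 6. A hyperbolic graph for $M$

We need Gromov's local-to-global principle for complexes that are not locally finite. The proof below follows the cutting method used in [Ol]. The area of a loop is the least number of faces in a van Kampen diagram for it.

**Lemma 6.1.** *For each $r$ there is $A_*$ with the following property. Suppose the faces of a 2-complex have perimeter at most $r$. Suppose that area is at most length for the boundary of every diagram that is a topological disc with at most $A_*$ faces. Then area is at most twice length for every null-homotopic loop.*

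*Proof.* We show by induction that a loop of area $A$ has length at least $\phi(A)=(A+\sqrt A)/2$. Since $\phi$ is subadditive and $\phi(A)\le A$, we may assume that a minimal diagram $D$ is a disc and that $A>A_*$.

Let $A_j$ count the faces all of whose vertices are at distance at least $jr$ from $\partial D$. For $j\ge1$, their union with its holes filled in consists of smaller minimal discs with no common edges. By induction, their total perimeter is at least $A_j/2$. Each perimeter edge lies on a face counted by $A_{j-1}$ but not by $A_j$. Thus $A_j\le2r(A_{j-1}-A_j)$, and every vertex is within $O_r(\log A)$ of $\partial D$.

Choose a forest of shortest paths to $\partial D$. The remaining interior edges are dual to a tree on the faces, of valence at most $r$. One of them splits this tree into parts of sizes $A',A''\ge(A-1)/r$. Cut $D$ along that edge and the forest paths from its ends. The two resulting loops have areas $A'$ and $A''$, by minimality. Hence
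$$|\partial D|\ge\phi(A')+\phi(A'')-O_r(\log A)\ge\phi(A)+c_r\sqrt A-O_r(\log A)$$
with $c_r>0$. This is at least $\phi(A)$ when $A_*$ is large. ∎

We use three standard facts about graphs from [BH, III.H.1–2]. In a $\delta$-hyperbolic graph, a loop of length $L$ can be filled by at most $L$ loops of length at most $r(\delta)$. Conversely, a linear filling bound implies hyperbolicity. In a $\delta$-hyperbolic graph, $(8\delta+1)$-local geodesics are quasigeodesics and are Hausdorff close to geodesics. In each case the constants depend only on the given constants.

**Proposition 6.2.**

(a) *$Y$ is hyperbolic with a universal constant.*

(b) *For each $L$ there is $C(L)$ as follows. Let a loop in $\mathcal B$ of length at most $L$ be trivial in $G$ and contain a vertex of level $k\le n-C(L)$. Then it is trivial in $F$. If also $k\ge C(L)$, it is trivial in $\pi_1S$.*

(c) *A geodesic of $X$ with levels at most $n-C$ projects to a uniform quasigeodesic in $Y$.*

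*Proof.* The $w_k$ decrease geometrically from $w_1<\mu/K$. So Lemma 2.1(c) gives:

> $(*)$ A loop of length at most $L$ that is trivial in $F$, and has a vertex of level at least $C_0(L)$, is trivial in $\pi_1S$.

By Proposition 5.1 there is a universal filling constant $r$ for $X$ and for its counterpart for $W$. Let $\mathcal L_V$ and $\mathcal L_W$ be the sets of loops in $\mathcal B$ of length at most $r$ that are trivial in $F$ and in $F'$ respectively. Attach faces along all these loops. By van Kampen's theorem, the resulting complex has fundamental group $G$.

By $(*)$, a face not in $\mathcal L_W$ lies below level $C_0(r)$. Symmetrically, a face not in $\mathcal L_V$ lies above level $n+1-C_0(r)$. As $n$ is large, a disc with at most $A_*$ faces cannot contain both kinds. Its boundary is therefore trivial in $F$ or in $F'$, and has area at most its length. Lemma 6.1 shows that area is at most twice length for all null-homotopic loops. This gives (a).

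A loop as in (b) bounds a diagram with at most $2L$ faces, all within distance $L+2rL$ of the given vertex. For large $C(L)$ they all belong to $\mathcal L_V$. Together with $(*)$, this gives (b). By (b), the projection in (c) is a local geodesic on any prescribed universal scale, provided $C$ is large enough. This gives (c). ∎

## 7. Carrier graphs

Fix a universal integer $\delta\geq1$ such that $Y$ has $\delta$-slim triangles, also when only vertices are considered, and satisfies the Gromov product inequality with constant $\delta$.

Let $\mathcal G\to\mathcal B$ be a map of a finite connected graph, sending edges to possibly constant edge paths. Call it *geodesic* if these paths lift to geodesics in $Y$. Given a lift $\tilde{\mathcal G}\to Y$ of the universal cover, its *hull* is the union of all geodesics between points of the image. Hulls are $2\delta$-quasiconvex.

**Proposition 7.1.** *There is a universal $C_1$ as follows. Let $\mathcal G\to\mathcal B$ be geodesic, with at most $m$ edges ($m\ge1$) and all levels at most $\beta$. If the image $H$ of $\pi_1\mathcal G$ in $F$ has infinite index, then its hulls have levels at most $\beta+C_1m$.*

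*Proof.* We may assume $\beta+C_1m\le n$. Lift $\tilde{\mathcal G}$ to $X$, where its edges are again geodesics. Let $T'$ be the union of the intervals $[\rho A,\rho B]$, where $A,B$ are the ends of a lifted edge. This is an $H$-invariant subtree. By Proposition 5.1, each of these intervals has $\operatorname{lev}<i-1$, where $i=\beta+C$.

The finite graph $H\backslash T'$ has rank at most $m$. Mark its branch vertices and the images of the vertices of $\mathcal G$. The latter include all vertices of valence one. By an Euler characteristic count, the marked points cut the graph into at most $5m$ arcs. Every lift of an arc lies in one of the intervals defining $T'$.

By (2), a track in $T'$ meets each lifted arc in length less than $h_{i-1}+2\le h_i/2$. After removing length $h_i/2$ from each end, it therefore projects into the union of the arcs of length at most $h_i/2$. Put $j=i+40m+8$. By Lemma 3.3, $T'$ contains no track of length $h_{j+1}$. By (2), all its intervals have $\operatorname{lev}\le j+1$.

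By Proposition 5.1, geodesics in $X$ between images of vertices of $\tilde{\mathcal G}$ have levels at most $j+C$. For $C_1$ large, Proposition 6.2(c) transfers this bound to $Y$. Slimness of quadrilaterals extends it to the whole hull. ∎

**Proposition 7.2.** *Suppose $1\le k\le g$ and $n\ge Ck^2$. If a $k$-tuple generates $G$, then $k=g$ and the tuple is the image of a basis of $F$ or of $F'$.*

*Proof.* The tuple defines an epimorphism $F_k\to G$. Consider maps $\mathcal G\to\mathcal B$ that induce it, up to conjugacy, under some identification $\pi_1\mathcal G\cong F_k$. Choose one of least total length. It is geodesic. After removing unnecessary vertices of valence one and two, $\mathcal G$ has at most $2k$ vertices and $3k$ edges.

If the image of $\pi_1\mathcal G$ in $F$ has finite index, Schreier's formula forces $k=g$ and index one. The map $\pi_1\mathcal G\to F$ is then an isomorphism, and we are done. The same applies to $F'$. So we assume both images have infinite index and derive a contradiction.

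*Step 1: a gap in the levels.* Fix a large universal integer $L$. Record the level of each vertex of $\mathcal G$ and the highest and lowest level on each edge. These are at most $8k$ numbers. Since $n\ge Ck^2$, some interval
$$[\ell-3C_1k-2L,\ \ell+3C_1k+2L]\subset[1,n],\qquad \ell\in\mathbb Z,$$
contains none of them. Call an edge *crossing* if it reaches level $\ell$. On each crossing edge fix a point that maps to a vertex of level $\ell$.

Delete the interiors of the crossing edges. Each remaining component lies entirely below or entirely above the interval. By Proposition 7.1 and its counterpart for $W$, the hulls of these components avoid the levels $[\ell-2L,\ell+2L]$.

Form a graph of groups with one vertex for each component, carrying the image of its fundamental group in $G$, and with the crossing edges as edges, carrying trivial groups. Its fundamental group $\hat G$ surjects onto $G$.

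*Step 2: $\hat G\to G$ is injective.* Otherwise there is a cyclic path $e_1\sigma_1\cdots e_q\sigma_q$ in $\mathcal G$, with $q\ge1$, that is trivial in $G$ and has the following form. Each $e_s$ is a crossing edge, each $\sigma_s$ lies in a component, and $\sigma_s$ is nontrivial in $G$ whenever $e_{s+1}=\bar e_s$.

Lift it to a closed path in $Y$, keeping the notation. Let $z_s$ be the chosen point on $e_s$, and let $[z_s,z_{s+1}]$ be a geodesic in $Y$.

**Claim.** *Some vertex of $e_s$, at least $100\delta$ after $z_s$, is within $2\delta$ of $[z_s,z_{s+1}]$.*

Let $\tau$ be the subpath of $e_s$ starting $100\delta$ after $z_s$ and ending when the level first reaches $\ell\pm L$. It spans at least $L-100\delta$ levels. It stays at distance at least $L$ from the hull $\mathcal H$ of the lifted component containing $\sigma_s$.

Suppose the claim fails. Consider the geodesic quadrilateral whose corners are $z_s$, the two ends of $\sigma_s$, and $z_{s+1}$. It shows that every vertex $u\in\tau$ is within $2\delta$ of a vertex $v$ on the part of $e_{s+1}$ up to $z_{s+1}$.

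Suppose first that $e_{s+1}\ne\bar e_s$ in $\mathcal G$. Slide the terminal end of $e_s$ along $\sigma_s$ and then along $e_{s+1}$ to $v$. This path avoids the open part of $e_s$ after $u$, even if $e_{s+1}=e_s$. So we may replace that part, which has length at least $L$, by a path of length at most $2\delta$ from $u$ to $v$. The new graph induces the same epimorphism and is shorter, a contradiction.

Hence $e_{s+1}=\gamma\bar e_s$ in $Y$, where $1\ne\gamma\in G$ preserves $\mathcal H$. The points $u$ and $\gamma^{-1}v$ lie on $e_s$, and their distances to $\mathcal H$ differ by at most $2\delta$.

Now $e_s$ is a geodesic ending in $\mathcal H$. If $u_1$ precedes $u_2$ on it and $d(u_2,\mathcal H)>3\delta$, then $u_2$ is within $\delta$ of a shortest path from $u_1$ to $\mathcal H$. Therefore
$$d(u_2,\mathcal H)\le d(u_1,\mathcal H)-d(u_1,u_2)+2\delta .$$
It follows that $d(u,\gamma^{-1}v)\le4\delta$. Thus $d(u,\gamma u)\le6\delta$ for every vertex $u\in\tau$.

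Geodesics from $u$ to $\gamma u$ project to loops in $\mathcal B$, and so to essential loops in $S$. For adjacent vertices $u$, these are freely homotopic in $S$, by Proposition 6.2(b) applied to a quadrilateral of length at most $12\delta+2$. So they represent one class $c$. If $i_0$ and $i_1$ are the lowest and highest levels on $\tau$, then
$$i(c,\mathbf a)\le6\delta\, h_{i_0+6\delta}\le h_{i_0+12\delta},\qquad i(c,\mathbf b)\le6\delta\, w_{i_1-6\delta}\le w_{i_1-12\delta}.$$
Since $i_1-i_0\ge L-100\delta>24\delta$, this contradicts (S3). The claim is proved.

Apply the claim in both directions around the cyclic path. It gives points $u^-,u^+$ of $e_s$, on opposite sides of $z_s$, whose Gromov products satisfy $(u^\pm\,|\,z_{s\pm1})_{z_s}\ge98\delta$. Since $(u^-\,|\,u^+)_{z_s}=0$, we obtain
$$(z_{s-1}\,|\,z_{s+1})_{z_s}\le2\delta,\qquad d(z_s,z_{s+1})\ge98\delta .$$
By induction, $(z_0\,|\,z_{s+1})_{z_s}\le3\delta$ for all $s\ge1$. So $d(z_0,z_s)$ strictly increases, which is impossible for a periodic sequence. This completes Step 2.

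*Step 3: the contradiction.* Since $\operatorname{dist}(S)>0$, Haken's lemma shows that $M$ is irreducible. By the Kneser–Stallings theorem, $G$ is not a nontrivial free product. Nor is it infinite cyclic, since $M$ is closed and is aspherical when $G$ is infinite. As $\hat G\cong G$, one component must carry all of $G$. By symmetry, assume it lies below the interval. Its hull then contains all geodesics between points in the $G$-orbit of one of its vertices.

Lift that vertex to $A\in X$. Since $F$ is transitive on the vertices of $T$, there is $\gamma\in F$ for which $[\rho A,\gamma\rho A]$ is a track of length $\lceil h_\ell\rceil$. This interval has $\operatorname{lev}=\ell$. By Propositions 5.1 and 6.2(c), a geodesic in $Y$ between the images of $A$ and $\gamma A$ comes within a bounded distance of level $\ell$. For large $L$, this contradicts Step 1. ∎

Since $n\ge\operatorname{dist}(S)/C$, this proves the Theorem, except for the distinctness of the two Nielsen classes.

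## 8. The two Nielsen classes are distinct

If the classes coincided, a basis of $F$ and a basis of $F'$ would have the same image in $G$. The next proposition excludes this. Its use of Whitehead's lemma follows Minsky [Mi].

**Proposition 8.1.** *No primitive element of $F$ has the same image in $G$ as a primitive element of $F'$.*

*Proof.* Let $u\in F$ be primitive. Its Whitehead graph has the boundary circles of $\Pi$ as vertices. Two are joined when the axis of $u$ enters and leaves a vertex of $T$ through the corresponding directions. By Whitehead's lemma [St], this graph is disconnected or has a cut vertex. In either case its vertex set can be written $U_1\sqcup\{v\}\sqcup U_2$, with $U_1,U_2$ nonempty and no edge between them.

Cap off $\Pi$ to a sphere, so that these vertices correspond to the faces of $\Theta$. The graph $\Theta$ consists of at most $6g$ horizontal saddle connections. Let $\Xi$ be the union of those lying between a $U_1$-face and a $U_2$-face.

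Suppose the axis contains a track of length $h_3$. By Lemma 3.1(c), the interior of the corresponding vertical segment crosses every saddle connection in $\Theta$ longer than $w_1$. It crosses none in $\Xi$. Hence $x(\Xi)\le6gw_1<\mu/2$.

Join the centre of the face $v$ to each of its corners by an arc that is vertical in $\Pi$. Together with $\Xi$, these arcs separate the $U_1$-faces from the $U_2$-faces. So their union contains a simple cycle separating two such faces. This cycle is either an essential curve in $\Theta$ or gives a wave, in both cases with $x<\mu/2$. This contradicts the definition of $\mu$ or Lemma 2.1(a).

By (2), all intervals in the axis therefore have $\operatorname{lev}\le3$. Choose a level zero vertex $A\in X$ over the axis. By Proposition 5.1, geodesics from $A$ to $u^mA$ have bounded levels. By (1), their lengths tend to infinity with $m$. By Proposition 6.2(c), both statements also hold for the corresponding geodesics in $Y$.

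If the image of $u$ also came from a primitive element of $F'$, there would be a vertex $A'\in Y$ such that geodesics from $A'$ to $u^mA'$ have levels at least $n-C$. Corresponding endpoints of the two families of geodesics are a fixed distance apart. For large $m$, the geodesics must therefore come within $2\delta$ of each other. This is impossible because $n$ is large. ∎

This completes the proof of the Theorem.

## References

- [Ao] T. Aougab, *Uniform hyperbolicity of the graphs of curves*, Geom. Topol. 17 (2013).
- [BH] M. Bridson and A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
- [Bo] B. Bowditch, *Uniform hyperbolicity of the curve graphs*, Pacific J. Math. 269 (2014).
- [BS1] I. Biringer and J. Souto, *Ranks of mapping tori via the curve complex*, J. Reine Angew. Math. 748 (2019).
- [BS2] I. Biringer and J. Souto, *Thick hyperbolic 3-manifolds with bounded rank*, arXiv:1708.01774.
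- [BZ] M. Boileau and H. Zieschang, *Heegaard genus of closed orientable Seifert 3-manifolds*, Invent. Math. 76 (1984).
- [He] J. Hempel, *3-manifolds as viewed from the curve complex*, Topology 40 (2001).
- [HJ] U. Hamenstädt and F. Jäckel, *Stability of Einstein metrics and effective hyperbolization in large Hempel distance*, arXiv:2206.10438.
- [KW] I. Kapovich and R. Weidmann, *Freely indecomposable groups acting on hyperbolic spaces*, Internat. J. Algebra Comput. 14 (2004).
- [Le] C. Lecuire, *An extension of the Masur domain*, in Spaces of Kleinian Groups, LMS Lecture Note Ser. 329 (2006); arXiv, 2019.
- [Li] T. Li, *Rank and genus of 3-manifolds*, J. Amer. Math. Soc. 26 (2013).
- [Lo] M. Lothaire, *Combinatorics on Words*, Addison-Wesley, 1983.
- [Mi] Y. Minsky, *On dynamics of $\mathrm{Out}(F_n)$ on $\mathrm{PSL}_2(\mathbb C)$ characters*, Israel J. Math. 193 (2013).
- [MM] H. Masur and Y. Minsky, *Geometry of the complex of curves I*, Invent. Math. 138 (1999).
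- [NS] H. Namazi and J. Souto, *Heegaard splittings and pseudo-Anosov maps*, Geom. Funct. Anal. 19 (2009).
- [Ol] Y. Ollivier, *A January 2005 Invitation to Random Groups*, Ensaios Matemáticos 10 (2005).
- [So] J. Souto, *Geometry, Heegaard splittings and rank of the fundamental group of hyperbolic 3-manifolds*, Geom. Topol. Monogr. 12 (2007).
- [ST] M. Scharlemann and M. Tomova, *Alternate Heegaard genus bounds distance*, Geom. Topol. 10 (2006).
- [St] J. Stallings, *Whitehead graphs on handlebodies*, in Geometric Group Theory Down Under, de Gruyter, 1999.
- [Wh] M. White, *Injectivity radius and fundamental groups of hyperbolic 3-manifolds*, Comm. Anal. Geom. 10 (2002).
- [Ze] M. Zevenbergen, *Arithmetic hyperbolic manifolds with bounded rank*, arXiv:2610.18841.
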